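\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{keythm}{Theorem}
\renewcommand{\thekeythm}{\Alph{keythm}}
\newtheorem{keycor}[keythm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[prop]{Example}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\SH}{\mathrm{SH}}
\newcommand{\VSH}{\check{\mathrm{SH}}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\age}{\mathrm{age}}

\begin{document}

\title{On the periodicity of symplectic cohomology\\ for Liouville domains with periodic Reeb flow}
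\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $W$ be any Liouville domain whose boundary has a periodic Reeb flow. We prove that the principal orbit is the leading term of an integral class $\fm\in\SH^\bullet(W)$ which is invertible in V-shaped symplectic cohomology. This removes the cocycle hypothesis, the Chern class hypothesis and the restriction to rational coefficients from the periodicity theorem of Gathercole and Simeonov. We deduce that $\SH^\bullet(W)$ is a finitely generated $\Z[\fm]$-module and that V-shaped symplectic cohomology is its base change to $\Z((\fm^{-1}))$. As an application, we prove their conjecture that K\"ahler orbifold compactifications of $\C^n$ by a smooth orbifold divisor are weighted projective spaces, without assuming that the orbifold points are isolated.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

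\section{Introduction}

\subsection{Scope of the paper and main results}

This paper concerns Liouville domains $W$ for which the Reeb flow $g_t$ on $Y=\partial W$ is periodic, normalised so that $g_1=\mathrm{id}$. The orbits of period one form a Morse--Bott family parametrised by $Y$. The generator corresponding to $1\in H^0(Y)$ is the \emph{principal orbit} $\check M_1$. When symplectic cohomology is graded, we write $-2I$ for its degree. One expects multiplication by $\check M_1$ to make the V-shaped symplectic cohomology $\VSH^\bullet(W)$, also known as Rabinowitz Floer cohomology, periodic.

\begin{eg}
Complements $\mathcal X\setminus\mathcal D$ of ample smooth orbifold divisors containing all the orbifold points are of this type. So is the Milnor fibre of any isolated quasihomogeneous hypersurface singularity of degree $d$ and weights $w_i$. Its natural compactification satisfies $c_1^{\mathcal X}=\lambda\mathcal D$ with $\lambda=1+\sum w_i-d$, which can have either sign.
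\end{eg}

When the circle action extends to the interior, periodicity of symplectic cohomology comes from the Seidel representation \cite{Rit14}. Uebele \cite{Ueb} treated actions which exist only on the boundary, under an index-positivity assumption, and also obtained finite generation; see \cite{BKK} for related results on prequantization bundles. For suitable smooth divisors the relevant class is the Borman--Sheridan class \cite{GP,Ton}, and Pomerleano and Seidel \cite{PS} proved finite generation over it in the anticanonical case. A related cocycle for Milnor fibres appears in \cite{CCJ}.

The most general result we know of is the main theorem of Gathercole and Simeonov \cite[\S 8]{GS}. It gives $\VSH^\bullet(W;\Q)\cong\VSH^{\bullet-2I}(W;\Q)$ provided that $c_1(W)$ is torsion and that $\check M_1$ can be completed to a cocycle by terms of higher action. They verify the second hypothesis by index arguments when $c_1^{\mathcal X}=\lambda\mathcal D$ with $\lambda>1$, and by rank computations for certain Calabi--Yau compactifications. They expect it to hold much more widely \cite[\S 9]{GS}. We show that neither hypothesis is needed.

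\begin{keythm}\label{thm:main}
Let $W$ be a Liouville domain with periodic Reeb flow on its boundary. There is an even class $\fm\in\SH^\bullet(W;\Z)$ represented by $\check M_1$ plus orbits of smaller period. For every commutative ring $\Bbbk$, the image of $\fm$ in $\VSH^\bullet(W;\Bbbk)$ is invertible.

If $c_1(W)$ is torsion and $\partial W$ is connected, then $\fm$ can be taken of degree $-2I$, so that
\[
\VSH^\bullet(W;\Bbbk)\cong\VSH^{\bullet-2I}(W;\Bbbk).
\]
\end{keythm}

The class $\fm$ also controls ordinary symplectic cohomology.

\begin{keythm}\label{thm:structure}
Let $W$ be as in Theorem \ref{thm:main} and let $\Bbbk$ be Noetherian.
\begin{enumerate}
\item $\SH^\bullet(W;\Bbbk)$ is a finitely generated $\Bbbk[\fm]$-module, and hence a finitely generated $\Bbbk$-algebra.
\item $\VSH^\bullet(W;\Bbbk)\cong\SH^\bullet(W;\Bbbk)\otimes_{\Bbbk[\fm]}\Bbbk((\fm^{-1}))$.
\item If $\Bbbk$ is a field, then either $\SH^\bullet(W;\Bbbk)=0$ or the powers of $\fm$ are linearly independent.
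\item In the graded case with $I\ne0$, the map $\fm:\SH^j\to\SH^{j-2I}$ is an isomorphism for all but finitely many $j$.
\end{enumerate}
\end{keythm}

Our application is to singularities. By a \emph{cone} we mean a normal affine variety $C=\operatorname{Spec}\mathcal R$ of dimension $n\ge2$, where $\mathcal R=\bigoplus_{j\ge0}\mathcal R_j$ and $\mathcal R_0=\C$, which is smooth away from its vertex.

\begin{keythm}\label{thm:cone}
Suppose that the link of a cone $C$ has a Liouville filling $W$ with the integral homology of a point and with $\SH^\bullet(W;\mathbb F_2)=0$. Then $\mathcal R$ is a graded polynomial ring. In particular, a cone whose link is the standard contact sphere is smooth.
\end{keythm}

\begin{keycor}\label{cor:wps}
Let $\mathcal X$ be a compact K\"ahler orbifold and $\mathcal D$ a smooth orbifold divisor such that $\mathcal X\setminus\mathcal D$ is biholomorphic to $\C^n$. Then $(\mathcal X,\mathcal D)\cong(\mathbb P(1,w_1,\dots,w_n),\mathbb P(w_1,\dots,w_n))$.
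\end{keycor}

For smooth $\mathcal X$, Corollary \ref{cor:wps} is due to Li and Zhou \cite{LZ1}. For isolated orbifold points it was conjectured in \cite[\S1.1]{GS}, and proved there when there is one such point. McLean \cite{McL} showed that a normal isolated threefold singularity with standard link is smooth, and reduced the higher-dimensional statement to Shokurov's conjecture on minimal discrepancies.

\begin{rem}
In \cite[Theorem 1.3]{LZ1}, the flatness of asymptotically conical Ricci-flat K\"ahler metrics on $\C^n$ with smooth link is reduced to Shokurov's conjecture for the asymptotic cone, that is, to the smoothness of that cone. It is the cone of an orbifold compactification of $\C^n$, so Corollary \ref{cor:wps} supplies this smoothness in every dimension.
\end{rem}

\subsection{Main ideas and proof strategies}

\subsubsection{The cocycle}
The differential of $\check M_1$ may involve exceptional orbits, and in general their indices do not rule this out. We do not compute this differential. Instead we consider the open book with page $W$ whose monodromy is the boundary twist defined by $g_t$. It again has a periodic Reeb flow (compare \cite{CDvK}), so it has a strong filling by Niederkr\"uger and Pasquotto \cite{NP}. Outside a compact set, the completed filling fibres over $\C$ with fibre $\widehat W$. Morally, $\fm$ counts sections, as in Seidel's exact sequence \cite{Sei03}. The principle that fillability constrains the monodromy is familiar from the theory of right-veering maps; see \cite{CHT} for higher dimensions.

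We have no control over the holomorphic spheres in the filling. We therefore realise the section count as one block of the Floer differential of a Hamiltonian on a \emph{closed} manifold. A winding number argument shows that the equation $d^2=0$ makes this block a chain map. The only virtual input is then the existence of the Floer complex of a closed manifold, in the form stated in Section \ref{sec:virtual}. All the counts which we evaluate are transverse and free of bubbles.

\subsubsection{Periodicity}
Here we follow the idea of \cite{Ueb,GS}: to leading order, multiplication by $\check M_1$ is rotation by the Reeb flow. Using flat Floer data makes the argument short and independent of gradings and coefficients.

\subsubsection{Compactifications of $\C^n$}
Periodicity and the Smith inequality show that each filtered symplectic cohomology group has rank one. This determines the Hilbert series of $\mathcal R$ in terms of the weights at a point of maximal isotropy. A family of rational curves through that point then produces polynomial generators.

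\subsection{Organisation of the paper}
Section \ref{sec:background} collects the Floer theory we use. Part \ref{part:one} constructs $\fm$ and proves Theorems \ref{thm:main} and \ref{thm:structure}. Part \ref{part:two} proves Theorem \ref{thm:cone} and Corollary \ref{cor:wps}.

\section{Background}\label{sec:background}

\subsection{Setup, conventions and notations}
We use the sign conventions of \cite{GS}. The Liouville form is $\lambda$, the contact form is $\alpha=\lambda|_Y$, and $\widehat W$ is the completion. The radial coordinate $\rho$ is extended by zero over the skeleton, and $g_t$ also denotes the flow of $\rho$ on $\{\rho>0\}=\R_+\times Y$. Fix $N$ such that all periods lie in $\frac1N\Z$, and let $Y_T$ be the fixed locus of $g_T$.

We set $S^1=\R/\Z$, $\omega(-,X_H)=dH$ and $\A_H(x)=\int H_t(x)\,dt-\int_x\lambda$. A trajectory \emph{from $x$ to $y$} solves $\partial_su+J(\partial_tu-X_H)=0$, with input $x$ at $s=+\infty$ and output $y$ at $s=-\infty$. In $\widehat W$ its energy is $\A_H(y)-\A_H(x)$. Groups are $\Z/2$-graded unless stated otherwise. On $\C$ we use $r=\pi|z|^2$ and $\theta=\arg z/2\pi$, so that $X_r=\partial_\theta$.

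\subsection{Filtration by period}\label{sec:filtration}
We recall some standard facts from \cite{CFO,CO}. Endpoints of intervals are always taken outside $\frac1N\Z$, and $T\pm$ stands for $T\pm\eta$ with $\eta>0$ small.

For $b>0$, let $\SH_{<b}$ be the Floer cohomology of a Hamiltonian of slope $b$. Thus $\SH_{<0+}=H^\bullet(W)$ and $\SH=\varinjlim\SH_{<b}$. Let $\VSH_{(a,b)}$ be V-shaped symplectic cohomology in the window of periods $(a,b)$, that is, of actions $(-b,-a)$, and put
\[
\VSH=\varinjlim_b\varprojlim_a\VSH_{(a,b)}.
\]
There are exact triangles
\begin{gather}
\VSH_{(a,b)}\to\VSH_{(a,c)}\to\VSH_{(b,c)}\xrightarrow{[1]}\qquad(a<b<c),\label{eq:tri1}\\
\SH_{<a}\to\SH_{<b}\to\VSH_{(a,b)}\xrightarrow{[1]}\qquad(0<a<b).\label{eq:tri2}
\end{gather}
The map $\SH\to\VSH$ is a unital ring map. Multiplication by a class in $\SH_{<1+}$ acts on both triangles, raising all endpoints by one.

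The group $A_T:=\VSH_{(T-,T+)}$ is the local Floer cohomology of the family $Y_T$, for any radial Hamiltonian which is strictly convex where its slope is $T$. In particular $A_0=H^\bullet(Y)$. There are products $A_T\otimes A_{T'}\to A_{T+T'}$, for which $1\in A_0$ is a unit. A class in $\SH_{<1+}$ acts on $A_T$ through its image in $A_1$.

If $F_t$ is a Hamiltonian computing $A_T$ locally, then $\rho+F_t\circ g_{-t}$ computes $A_{T+1}$. The map $u(s,t)\mapsto g_tu(s,t)$ identifies the two local complexes, with orientation lines identified by $dg_t$. This defines the \emph{rotation isomorphism}
\[
\mathcal S:A_T\xrightarrow{\ \cong\ }A_{T+1},\qquad\text{and}\qquad\check M_1=\mathcal S(1)\in A_1.
\]
The cocycle hypothesis of \cite{GS} says that $\check M_1$ lies in the image of $\SH_{<1+}\to A_1$.

\subsection{Floer theory on closed manifolds}\label{sec:virtual}
Let $M$ be a closed symplectic manifold, $K$ a non-degenerate Hamiltonian and $J$ a compatible almost complex structure. For contractible orbits $x,y$, let $\overline{\mathcal M}_E(x,y)$ be the compact space of stable broken trajectories from $x$ to $y$, with sphere bubbles allowed, of total energy $E$ and index one.

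Given $E_0$, the construction of the integral Floer complex by Bai and Xu (\cite{BX1}, \cite[Theorem A]{BX2}) provides integers $n_E(x,y)$ for $E\le E_0$. Finitely many are nonzero, and they have the following properties.
\begin{itemize}
\item[(V1)] $\sum_z\sum_{E'+E''=E}n_{E'}(x,z)\,n_{E''}(z,y)=0$.
\item[(V2)] If $\overline{\mathcal M}_E(x,y)$ consists of regular unbroken trajectories without bubbles, then $n_E(x,y)$ is their signed count. In particular it is zero if the space is empty.
\end{itemize}
Property (V1) is $d^2=0$. Property (V2) holds because $n_E(x,y)$ counts the zeros with trivial isotropy of an arbitrarily $C^0$-small perturbation of a Kuranishi section, and only finitely many moduli spaces are involved.

\begin{rem}
Rational numbers with these properties go back to \cite{FO}. They suffice for Theorems \ref{thm:main} and \ref{thm:structure} over $\Q$.
\end{rem}

\part{An unconditional periodic structure}\label{part:one}

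\section{An auxiliary closed manifold}\label{sec:model}

\subsection{Closing up the open book}
Consider the exact symplectic manifolds
\[
U_1=\big(\{(x,B,\theta)\in\widehat W\times\R\times S^1: B>\rho(x)\},\ \lambda+B\,d\theta\big),\qquad
U_2=\big(\R_+\times Y\times\C,\ \rho\alpha+r\,d\theta\big).
\]
Glue $\{\rho>0\}\subset U_1$ to $\{z\ne0\}\subset U_2$ by
\[
(\rho,y,B,\theta)\longmapsto\big(\rho,\ g_\theta y,\ \sqrt{(B-\rho)/\pi}\;e^{2\pi i\theta}\big).
\]
This preserves the primitives, since $\rho(\alpha+d\theta)+(B-\rho)d\theta=\rho\alpha+B\,d\theta$. Call the result $U$. The function $B$, which equals $\rho+r$ on $U_2$, is a proper submersion $U\to(0,\infty)$. It generates a circle action, given by $(g_t,e^{2\pi it})$ on $U_2$.

\begin{prop}\label{prop:closed}
For every $B_1>1$ there is a closed symplectic manifold
\[
M=M_-\cup\{\tfrac12\le B\le B_1\}\cup M_+,
\]
where the disjoint compact pieces $M_-$ and $M_+$ are attached along $B=\frac12$ and $B=B_1$ respectively.
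\end{prop}

\begin{proof}
Take the symplectic cuts of $U$ at $B=\frac14$ and $B=B_1+1$. The result is a compact orbifold, namely a circle reduction of $U\times S^2$ at a regular value. Its singular points lie in the two cut loci. By \cite[Theorem 1]{NP}, such an orbifold has a symplectic resolution supported in any given neighbourhood of its singular set.
\end{proof}

\subsection{Hamiltonians on the fibre}\label{sec:fibre}
Fix $0<\epsilon<1/N$. Fix also a compatible $J_W$ on $\widehat W$ which is cylindrical, of contact type and $g_t$-invariant on $\{\rho\ge1\}$. A large constant $\rho_1$ will be chosen in Corollary \ref{cor:confine}. Choose two functions of $\rho$ as follows.
\begin{itemize}
\item $L$ vanishes for $\rho\le2$, is concave on $[2,3]$ and has slope $-\epsilon$ near $[3,\rho_1-1]$. After that it is convex, with a non-degenerate minimum at $\rho_1$ and slope $\epsilon$ on $[\rho_1+1,\infty)$.
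\item $k$ is convex, is constant for $\rho\le1$ and equals $\rho$ near $[3,\infty)$. The sum $k+L$ has slope $1-\epsilon$ on $[2,3]$.
\end{itemize}
Make a small $S^1$-dependent perturbation $L_t$ of $L$ near $\{\rho=\rho_1\}$, and a small $S^1$-dependent perturbation $k_\theta$ of $k$ in $\{\rho<3\}$, supported where $L$ vanishes. We arrange that all orbits of $k+L$ in $\{\rho<3\}$ lie in $\{\rho<2\}$, and note that $k_\theta\ge\rho$. Let $\mu_t$ be a small function supported in $\{\rho<3\}$, and set
\begin{equation}\label{eq:fibreham}
L'_t=L_t+\mu_t,\qquad H_t=k_{-t}+L_t\circ g_{-t}.
\end{equation}
For generic perturbations, both $L'$ and $H$ are non-degenerate and regular with respect to $J_W$ \cite{FHS}. Their slopes at infinity are $\epsilon$ and $1+\epsilon$, so
\[
\HF(L')=H^\bullet(W),\qquad\HF(H)=\SH_{<1+}.
\]

Call an orbit \emph{outer} if it lies near $\{\rho=\rho_1\}$ and \emph{inner} otherwise. For both Hamiltonians, the outer orbits have smaller action than the inner ones. They therefore generate quotient complexes $Q(L')$ and $Q(H)$, which compute $A_0$ and $A_1$. The two quotient maps induce the restriction $H^\bullet(W)\to H^\bullet(Y)$ and the map $\SH_{<1+}\to A_1$.

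Rotation $q\mapsto g_tq$ is an action-preserving bijection from the outer orbits of $L'$ to those of $H$, and it induces $\mathcal S$. We may assume that the actions of any two outer orbits differ by less than $1$.

\subsection{A Hamiltonian on the base}\label{sec:base}
Let $a>0$ be small. On the disc $\{r\le4\}\subset\C$, let $G$ be a $C^2$-small Morse function with exactly three critical points: a minimum at $0$, a saddle, and a maximum $c$ with $\theta(c)=0$. We require that, up to additive constants,
\[
G=ar\ \text{ on }\{r\le2\},\qquad G=-a\pi|z-c|^2\ \text{ on a disc }D_c\text{ about }c,\qquad G=-ar\ \text{ near }\{r=4\}.
\]
Extend $G$ to $\{r\ge4\}$ as a concave function of $r$ with final slope $-\frac32$, whose second derivative is nonzero at the radius $r_*$ where the slope is $-1$. Near that circle add $-\delta\cos2\pi(\theta+t)$, cut off radially, with $\delta>0$ small. Two non-constant orbits remain:
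\[
\gamma(t)=(r_*,-t),\qquad\gamma'(t)=(r_*,\tfrac12-t),\qquad\text{with }\A_G(\gamma)<\A_G(\gamma').
\]
Put $E_G=\A_G(\gamma)-\A_G(c)$.

\begin{lem}\label{lem:base}
The trajectories of $(G,i)$ from $c$ to $\gamma$ are regular and of index one, and their signed count is $\pm1$.
\end{lem}

\begin{proof}
The minimum, the saddle, $c$, $\gamma$ and $\gamma'$ have degrees $0,1,2,3,4$. In real dimension two, automatic transversality \cite{Wen} shows that trajectories of positive index are regular and that there are none of negative index. So the Floer complex is defined, and it has one copy of $\Z$ in each of these five degrees. Its cohomology is that of $-\frac32r$, namely $\Z$ in degree $4$. This forces the differential from degree $2$ to degree $3$ to be $\pm1$.
\end{proof}

\subsection{Floer data on $M$}
Let $U^\circ=\{B-k_\theta\ge1\}\cup\{\rho\ge3\}\subset U$, and define $f:U^\circ\to\C$ by
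\[
r\circ f=B-k_\theta(x),\qquad\theta\circ f=\theta.
\]
We write $r$ for $r\circ f$ from now on. On $\{\rho\ge3\}\subset U_2$, the map $f$ is the projection to $\C$.

Over $\{r\ge1\}$ we have coordinates $(x,r,\theta)$, in which
\[
\omega=d\lambda+d(r+k_\theta)\wedge d\theta,\qquad X_r=\partial_\theta-X_{k_\theta},\qquad X_\theta=-\partial_r.
\]
These two vector fields commute and span the symplectic complement of the fibres. So $f$ is a flat symplectic fibration there, and parallel transport identifies it locally with a product $\widehat W\times\C$.

The function $\widetilde L_t=L_t\circ g_\theta$ is invariant under parallel transport. Indeed, on $\{\rho\ge3\}$ it is pulled back from the factor $\R_+\times Y$ of $U_2$, and on the rest of its support both $L$ and $k$ are radial. On $U^\circ$, define
\[
K_t=G_t\circ f+\widetilde L_t+\chi\cdot\mu_t.
\]
The last term is defined in the parallel trivialisation over $D_c$. Here $\chi$ is a function of $|z-c|$, supported in $D_c$ and equal to $1$ near $c$. Let $J$ be $J_W$ on the fibres and the lift of $i$ on their symplectic complements. Then $f$ is holomorphic, and on $\{\rho\ge3\}\subset U_2$ the pair $(K,J)$ is the product of $(L,J_W)$ and $(G,i)$.

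Extend $K$, $J$ and $f$ smoothly over the relatively compact set $M_-\cup(\{B\ge\frac12\}\setminus U^\circ)$, with $f$ taking values in the disc $\{r\le1\}$ there. For a large constant $b_1$, choose $B_1$ so that $M$ contains
\[
M^{\mathrm{in}}=M_-\cup\{B\ge\tfrac12,\ \max(\rho,r)<b_1^2\}
\]
away from $M_+$. Extend $K$ and $J$ arbitrarily from the closure of $M^{\mathrm{in}}$ to $M$.

Let $C_0$ be a circle about $c$ in the interior of the disc where $\chi=1$, and let $C_1=\{r=4\}$. If $\mu$ is small, there are no orbits over $D_c\setminus\{c\}$, because the angular velocity about $c$ lies in $(-1,0)$. The orbits of $K$ in $M^{\mathrm{in}}$ are therefore of three kinds.
\begin{enumerate}
\item Orbits over $c$. These are the orbits of $L'$.
\item Orbits over $\gamma$ or $\gamma'$. By the formula for $X_r$, a map $(w(s,t),\gamma(t))$ solves Floer's equation for $K$ exactly when $w$ solves it for the Hamiltonian $H$ of \eqref{eq:fibreham}. So the orbits over $\gamma$ are the orbits of $H$. Over $\gamma'$ one obtains $H$ shifted in time by $\frac12$.
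\item Orbits over the saddle or over the disc $\{r\le1\}$. These project between $C_0$ and $C_1$, and have winding number zero about $c$.
\end{enumerate}
Orbits of the first two kinds are non-degenerate, as are those of the third kind in $\{\rho\ge3\}$. We make $K$ non-degenerate by a small perturbation supported near the remaining orbits in $M$. This preserves the description above.

\section{Energy and winding estimates}

\subsection{Long necks}
The following crossing estimate is in the spirit of \cite{Hein}.

\begin{lem}\label{lem:neck}
Let $(K,J)$ be a Floer datum on a symplectic manifold with complete metric. Let $\ell$ be a function with values in $[b_0,b_1]$, and put $V=\ell^{-1}(b_0,b_1)$. Suppose that, for some constant $C$:
\begin{enumerate}
\item[(i)] $\ell$ is $C$-Lipschitz and is preserved by the flow $\phi_K^t$;
\item[(ii)] every loop $y$ in $V$ satisfies $\|\dot y-X_K\|_{L^2}\ge1/C$;
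\item[(iii)] the family $J_t=(\phi^t_K)^*J$, $t\in[-1,2]$, has geometry bounded by $C$ on $[-1,2]\times V$.
\end{enumerate}
Then the oscillation of $\ell$ along a trajectory or a $J$-holomorphic sphere of energy $E$ is at most $C'(E+1)$, where $C'$ depends only on $C$ and the dimension.
\end{lem}

\begin{proof}
For spheres this is the monotonicity lemma \cite{Sik}. Let $u$ be a trajectory. The graph of $(\phi_K^t)^{-1}u(s,t)$ over $[s_0-1,s_0+1]\times[-1,2]$ is holomorphic for $i\oplus J_t$, and has area at most $6+3E$. Apply monotonicity to disjoint balls of a fixed radius, centred on the part of the graph over $\{s_0\}\times[0,1]$. This bounds the oscillation of $\ell$ on every loop $u(s_0,\cdot)$ by some $O=C''(E+1)$.

Now let $m(s)=\int_0^1\ell(u(s,t))\,dt$ and $e(s)=\|\partial_su(s,\cdot)\|_{L^2}$. If $m(s)\in(b_0+O,b_1-O)$, then $u(s,\cdot)$ lies in $V$. In that case $e(s)\ge1/C$, and so $|m'(s)|\le Ce(s)\le C^2e(s)^2$. Hence $m$ varies by at most $C^2E$ within this interval, and the total oscillation is at most $C^2E+4O$.
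\end{proof}

\begin{cor}\label{cor:confine}
One can choose $\rho_1$, and then for any $E_0\ge E_G+1$ one can choose $b_1$, with the following property. Consider a stable broken trajectory in $M$, of energy $E\le E_0$, with an end over $c$ or $\gamma$. Let $\Sigma$ be the union of its cylinders and of the spheres which meet them. Then:
\begin{enumerate}
\item $\Sigma\subset M^{\mathrm{in}}$;
\item if $E\le E_G+1$ and that end is an outer orbit, then $\Sigma\subset\{\rho>4\}$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), choose $b_0$ so that $L$ and $G$ have reached their final slopes at $\rho=(b_0-1)^2$ and $r=(b_0-1)^2$ respectively. Let $\ell$ be $\sqrt{\max(\rho,r)}$, truncated to $[b_0,b_1]$ and extended by constants.

The functions $\sqrt\rho$ and $\sqrt r$ are Lipschitz and invariant where they exceed $b_0-1$, which gives (i). On a loop in $V$, one of these two functions exceeds $b_0$ at time zero. If it later falls to $b_0-1$, then (ii) follows from the Lipschitz bound. Otherwise, project the loop to $\R_+\times Y$ or to $\C$, and use that $\epsilon$ is not a Reeb period and that $\frac32\notin\Z$.

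Where $\rho$ is large, the data split off a metric cone, on which the flow acts by holomorphic isometries. Where $r$ is large, the manifold is locally $\widehat W\times\C$, with fibre data independent of $r$. This gives (iii). All constants are independent of $b_1$.

There are no orbits in $V$, so Lemma \ref{lem:neck} can be applied to each cylinder in turn, and then to the spheres. Statement (1) follows once $b_1-b_0>2C'(E_0+1)$.

For (2), use (1) to regard $\Sigma$ as a subset of $M_-\cup\{B\ge\frac12\}$. Repeat the argument with $\sqrt\rho$, truncated to $[2,\sqrt{\rho_1-1}]$. On the corresponding region $V$, the data are the product of $(-\epsilon\rho,J_W)$ and $(G,i)$. The constants therefore depend only on $\epsilon$, $J_W$ and $G$, and $\rho_1$ can be chosen first.
\end{proof}

\subsection{Winding numbers}
Let $C$ be one of the circles $C_0,C_1$, and let $\vartheta$ be the angle about its centre. Near $C$ we have $X_G=-a\,\partial_\vartheta$. For an orbit $x$ in $M^{\mathrm{in}}$, define
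\[
\mathrm{ht}_C(x)=\begin{cases}0&\text{if $f\circ x$ lies inside $C$},\\ a+\int_{f\circ x}d\vartheta&\text{if $f\circ x$ lies outside $C$}.\end{cases}
\]

\begin{lem}\label{lem:winding}
If $u$ is a trajectory in $M^{\mathrm{in}}$ from $x$ to $y$, then $\mathrm{ht}_C(y)\le\mathrm{ht}_C(x)$. If equality holds, then $f\circ u$ stays on one side of $C$.
\end{lem}

\begin{proof}
The map $v=f\circ u$ solves Floer's equation for $G$ wherever it is close to $C$. Replace $C$ by a nearby concentric circle transverse to $v$. Orient $\Gamma=v^{-1}(C)$ as the boundary of the preimage of the inside, and let $\xi$ be a positive tangent vector to $\Gamma$.

The vector $dv(j\xi)$ points strictly into the disc. Since $dv-X_G\otimes dt$ is complex linear and $X_G$ is tangent to $C$, it follows that $(v^*d\vartheta+a\,dt)(\xi)>0$. Stokes' theorem on the preimage of the outside gives
\[
\mathrm{ht}_C(x)-\mathrm{ht}_C(y)=\int_\Gamma(v^*d\vartheta+a\,dt).
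\]
The right-hand side is positive unless $\Gamma$ is empty.
\end{proof}

\begin{prop}\label{prop:breaking}
Consider stable broken trajectories in $M$ of energy at most $E_0$.
\begin{enumerate}
\item If both ends lie over $c$, or both lie over $\gamma$, then the trajectory is a broken trajectory of $L'$, respectively $H$, in the fibre. It has no bubbles, and its components are regular in $M$.
\item If the input lies over $c$ and the output over $\gamma$, then every intermediate orbit lies over $c$ or over $\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
By Corollary \ref{cor:confine}, the cylinders lie in $M^{\mathrm{in}}$. On the three kinds of orbits, $\mathrm{ht}_{C_0}$ takes the values $0$, $a-1$ and $a$, while $\mathrm{ht}_{C_1}$ takes the values $0$, $a-1$ and $0$. Lemma \ref{lem:winding} therefore gives the following.
\begin{itemize}
\item A cylinder starting over $c$ ends over $c$, $\gamma$ or $\gamma'$. In the first case it projects inside $C_0$.
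\item A cylinder starting over $\gamma$ or $\gamma'$ ends over $\gamma$ or $\gamma'$, and projects outside $C_1$.
\end{itemize}
Inside $C_0$ and outside $C_1$, the projection solves Floer's equation for $G$. So it cannot run from $\gamma'$ to $\gamma$, and it is independent of $s$ if its two ends agree. This proves (2), and shows that the cylinders in (1) lie in the fibre.

A sphere meeting one of these cylinders lies in $M^{\mathrm{in}}$, and $f$ is holomorphic on it wherever $r>1$. By the maximum principle the sphere lies in a single fibre. The fibres are exact, so it is constant.

Finally, the linearised operator is triangular with respect to the vertical subbundle. Its diagonal entries are the operator in the fibre, which is surjective, and the operator of a trivial cylinder in $\C$, which is invertible. So the cylinders are regular. Their indices agree with those in the fibre, and so do their signs, up to the usual Koszul convention.
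\end{proof}

\section{Constructing the cocycle}

\begin{prop}\label{prop:cocycle}
The class $\check M_1$ lies in the image of $\SH_{<1+}(W;\Z)\to A_1$.
\end{prop}

\begin{proof}
For an orbit $q$ of $L'$ and an orbit $x$ of $H$, write $q_c$ and $x_\gamma$ for the corresponding orbits of $K$, and put
\[
E(q,x)=E_G+\A_H(x)-\A_{L'}(q).
\]
Take $E_0$ larger than $E_G+1$ and than all these numbers. Choose $M$ by Corollary \ref{cor:confine}, and define
\[
\Psi:\CF(L')\to\CF(H),\qquad\Psi(q)=\sum_xn_{E(q,x)}(q_c,x_\gamma)\,x.
\]
The coefficient is understood to be zero if $x_\gamma$ is not contractible in $M$.

\medskip\noindent\textbf{Step 1: $\Psi$ is a chain map up to sign.}
Apply (V1) to $q_c$, $x_\gamma$ and the energy $E(q,x)$. A nonzero term gives a stable broken trajectory through the intermediate orbit $z$. By Proposition \ref{prop:breaking}(2), either $z=q'_c$ or $z=x'_\gamma$.

In the first case, Proposition \ref{prop:breaking}(1) and (V2) show that $E'=\A_{L'}(q')-\A_{L'}(q)$, and that $n_{E'}(q_c,q'_c)$ is the coefficient of $q'$ in $dq$. Then $E''=E(q',x)$. These terms therefore add up to the coefficient of $x$ in $\Psi(dq)$. In the same way, the terms with $z=x'_\gamma$ add up to the coefficient of $x$ in $\pm d\Psi(q)$. Hence $d\Psi=\pm\Psi d$.

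\medskip\noindent\textbf{Step 2: the leading term.}
Suppose that $x$ is outer. Then $E(q,x)\le E_G+1$ for every $q$. By Corollary \ref{cor:confine}(2), every element of $\overline{\mathcal M}_{E(q,x)}(q_c,x_\gamma)$ has its cylinders and adjacent spheres in the product region $\{\rho>4\}$. This region is exact, so there are no bubbles. In particular, the moduli space is empty if $q$ is inner.

If $q$ is outer, each component is a pair $(w,v)$ of trajectories of $L$ and $G$. Both factors are regular, so a configuration of index one is unbroken. The factor $v$ runs from $c$ to $\gamma$ and has index one. So $w$ has index zero and is independent of $s$, which means that $x=g_tq$. By (V2) and Lemma \ref{lem:base}, $\Psi$ descends to a map $Q(L')\to Q(H)$ which induces $\pm\mathcal S$ on even classes.

\medskip
The unit of $H^\bullet(W)=\HF(L')$ restricts to $1\in A_0$. Hence $\pm\Psi_*(1)\in\SH_{<1+}$ maps to $\mathcal S(1)=\check M_1$.
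\end{proof}

Let $\fm\in\SH_{<1+}(W;\Z)$ be a lift of $\check M_1$. The map to $A_1$ preserves degrees. We may therefore replace $\fm$ by its even part or, in the graded case, by its part of degree $-2I$.

\section{Proof of the main theorems}

We now work over an arbitrary commutative ring $\Bbbk$.

\subsection{The rotation operator and the product}
The next lemma is an ungraded version, with arbitrary coefficients, of a result in \cite[\S7]{GS}.

\begin{lem}\label{lem:rotation}
For all $T$ and all $y\in A_T$, we have $\check M_1\cdot y=\mathcal S(y)$.
\end{lem}

\begin{proof}
Let $h(\rho)$ be a steep V-shaped profile with irrational slopes. We take it to have a non-degenerate minimum at $\rho=1$, where its value is negative and close to zero. Let $\kappa(\rho)$ equal $\rho-1$ for $\rho\ge\frac12$ and be constant near the skeleton. Put $F_T=h+T\kappa$. If $h$ is steep enough, the only orbits of $F_T$ with action near $-T$ form the family $\{1\}\times Y_T$, and they compute $A_T$.

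On the pair of pants $P$, choose maps $\tau_1,\tau_2:P\to S^1$. We require $\tau_i$ to equal $t$ on the $i$-th input and on the output, and to vanish on the other input. For $j=0,1$, the product $A_j\otimes A_T\to A_{j+T}$ is defined by a small perturbation of the Hamiltonian one-form
\[
\mathcal K_j=F_j\,d\tau_1+F_T\,d\tau_2.
\]
This form is flat, because functions of $\rho$ Poisson commute. The action of the output family is exactly the sum of the actions of the two input families. So the energy of the contributing solutions tends to zero with the size of the perturbation.

We claim that, for any fixed small $\eta>0$, these solutions eventually lie in $\{|\rho-1|<\eta\}$. Otherwise we can choose on each of them a point where $|\rho-1|=\eta$. There is no bubbling, so we obtain a pointed limit of energy zero, defined on $P$ or on a cylinder. The function $\rho$ is constant on this limit. Hence one of $F_j$, $F_T$ and $F_j+F_T$ has a one-periodic orbit at a level $1\pm\eta$, which is false for small $\eta$.

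Near $\{\rho=1\}$, the map $u\mapsto g_{\tau_1}u$ transforms the equation for $\mathcal K_0$ into the equation for $\mathcal K_1$. Choose the perturbations and almost complex structures to correspond under it. We obtain an oriented bijection of moduli spaces which rotates the first input and the output, and fixes the second input. Therefore $\mathcal S(1)\cdot y=\mathcal S(1\cdot y)=\mathcal S(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:cocycle} gives the class $\fm$. By Lemma \ref{lem:rotation}, it acts by isomorphisms $A_T\to A_{T+1}$. Using \eqref{eq:tri1}, the five lemma and induction on the number of periods in $(a,b)$, we find that
\begin{equation}\label{eq:window}
\fm:\VSH_{(a,b)}\xrightarrow{\ \cong\ }\VSH_{(a+1,b+1)}
\end{equation}
for every finite window. Passing to the limit, multiplication by $\fm$ is bijective on the unital ring $\VSH$. So $\fm$ is invertible.
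\end{proof}

\subsection{Finite generation and localisation}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
(1) By Lemma \ref{lem:rotation}, $\bigoplus_{T>0}A_T$ is a finitely generated $\Bbbk[\fm]$-module. The images of the maps $\SH_{<T+}\to A_T$ form a graded submodule, which is finitely generated because $\Bbbk[\fm]$ is Noetherian. Lift homogeneous generators to classes $y_i\in\SH_{<T_i+}$, and add generators of $H^\bullet(W)$ with $T_i=0$. Induction using \eqref{eq:tri2} shows that
\begin{equation}\label{eq:span}
\SH_{<b}\text{ is spanned over $\Bbbk$ by the classes }\fm^jy_i\text{ with }T_i+j<b.
\end{equation}
This proves (1).

(2) Let $\mathcal F_b=\varinjlim_j\SH_{<b+j}$, where the maps are multiplication by $\fm$. Then $\fm:\mathcal F_{b-1}\to\mathcal F_b$ is an isomorphism. Let $x:\mathcal F_b\to\mathcal F_b$ be its inverse followed by the continuation map. By \eqref{eq:span}, $\mathcal F_b$ is a finitely generated $\Bbbk[x]$-module, and by construction $\mathcal F_b[x^{-1}]=\SH[\fm^{-1}]$.

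Take the direct limit of \eqref{eq:tri2} along $\fm$ and use \eqref{eq:window}. This gives exact sequences
\[
0\to\mathcal F_b/x^l\mathcal F_b\to\VSH_{(b-l,b)}\to\ker(x^l)\to0.
\]
The transition maps between the kernels are multiplication by $x$. The $x$-power torsion of $\mathcal F_b$ has bounded exponent, so the inverse limit of the kernels vanishes. Hence
\[
\varprojlim_l\VSH_{(b-l,b)}=\mathcal F_b\otimes_{\Bbbk[x]}\Bbbk[[x]].
\]
The direct limit over $b$ inverts $x$, and (2) follows.

(3) If a nonzero polynomial in $\fm$ vanishes in $\SH$, then $\VSH=0$ by (2). By \cite{Rit13}, this is equivalent to $\SH=0$.

(4) By (1), the kernel and cokernel of $\fm$ are finitely generated $\Bbbk$-modules. So they are supported in finitely many degrees.
\end{proof}

\begin{rem}
In the graded case with $I\neq0$, one usually takes the limits degreewise. Then $\mathcal F_b$ is already complete, and (2) becomes $\VSH=\SH[\fm^{-1}]$.
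\end{rem}

\part{Application to singularities}\label{part:two}

\section{Orbifold compactifications of $\C^n$}

Let $C$ and $W$ be as in Theorem \ref{thm:cone}. After dividing the grading, we may assume that $\C^*$ acts effectively. Let $\mathcal D=[(C\setminus0)/\C^*]$, so that $\mathcal R_j=H^0(\mathcal D,\mathcal O(j))$ by normality. The link $Y$ has a contact form whose Reeb flow is the action of $e^{2\pi it}$, and $T\widehat W|_Y\cong TC|_Y$ equivariantly. Floer groups in this section have coefficients in $\mathbb F_2$. They are $\Z$-graded because $W$ is acyclic.

The link is an integral homology sphere, so $H^2_{S^1}(Y;\Z)=H^2(BS^1;\Z)$. Hence $\det TC|_Y$ is a trivial line bundle on which the circle acts with some weight, which we now denote by $r$. The Euler sequence gives $c_1(\mathcal D)=r\,c_1(\mathcal O(1))$.

\subsection{Indices of the Reeb orbits}
At a point of $Y_T$, let $\age_T$ be the sum of the numbers $\theta_j\in[0,1)$ for which $e^{2\pi i\theta_j}$ are the eigenvalues of $g_T$ on $TC$. A component $Y'\subset Y_T$ contributes
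\begin{equation}\label{eq:index}
H^{\bullet+2\iota}(Y'),\qquad\iota=rT-\age_T\in\Z,
\end{equation}
to $A_T^\bullet$; compare \cite[\S3]{GS} and \cite[Proposition 3.4]{LZ1}. Indeed, the linearised flow is a unitary path whose determinant winds by $rT$. Up to conjugation and homotopy it is a diagonal path with rotation numbers $\vartheta_j$, where $\sum\vartheta_j=rT$. For such a path the lowest degree is $-2\sum\lfloor\vartheta_j\rfloor$.

Write $\dim Y_T=2m_T-1$, with $m_T=0$ if $Y_T$ is empty, and put $\nu(T)=\sum_{0<T'\le T}m_{T'}$.

\begin{prop}\label{prop:numerics}
Every non-empty $Y_T$ with $T>0$ is connected and satisfies
\[
rT-\age_T=\nu(T).
\]
In particular $r=\nu(1)>0$, so $\mathcal D$ is Fano.
\end{prop}

\begin{proof}
Since $\SH=0$, the triangle \eqref{eq:tri2} identifies $\SH_{<b}$ with a shift of $\varinjlim_c\VSH_{(b,c)}$. By \eqref{eq:window}, it follows that $\dim\SH_{<b}=\dim\SH_{<b+1}$. On the other hand, the Smith inequality \cite{Sei15,SZ} gives $\dim\SH_{<b}\le\dim\SH_{<2b}$ for irrational $b>0$.

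Without crossing a period, any $b$ can be moved to an irrational number such that $2^jb\in\Z+(0,\frac1N)$ for some $j$. Therefore
\[
\dim\SH_{<b}\le\dim H^\bullet(W)=1\qquad\text{for all }b.
\]

Each component of $Y_T$ contributes rank at least two to $A_T$. By \eqref{eq:tri2}, $Y_T$ is connected, and
\[
0\to\SH^\bullet_{<T+}\to A_T^\bullet\to\SH^{\bullet+1}_{<T-}\to0
\]
is exact with both outer terms of rank one. By \eqref{eq:index}, the generators of $A_T$ have degrees $-2\iota$ and $-2\iota+2m_T-1$.

Suppose inductively that $\SH_{<T-}$ lies in degree $-2(\nu(T)-m_T)$, as it does for the smallest period. By parity, it is the odd generator which maps onto this group. Hence $\iota=\nu(T)$, and $\SH_{<T+}$ lies in degree $-2\nu(T)$.
\end{proof}

\begin{rem}
This use of the Smith inequality is borrowed from the work of \c Cineli, Ginzburg and G\"urel on pseudo-rotations. For star-shaped domains with periodic Reeb flow the rank one property is known; see the discussion in \cite{CGG}.
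\end{rem}

\subsection{Pinning down the Hilbert series}
Let $w$ be the largest order of a stabiliser in $C\setminus0$, so that $1/w$ is the smallest period. Let $p$ be any point with stabiliser $\mu_w$. Write the weights of $\mu_w$ on $T_pC$ as $b_1,\dots,b_n\in\{1,\dots,w\}$, where $b_1=w$ corresponds to the direction of the orbit.

\begin{prop}\label{prop:hilbert}
The Hilbert series $P(q)=\sum_j\dim\mathcal R_j\,q^j$ equals $\prod_{j=1}^n(1-q^{b_j})^{-1}$.
\end{prop}

\begin{proof}
\textbf{Step 1: a product formula.}
For $\zeta=e^{2\pi iT}$, write $m(\zeta)=m_T$. This is the dimension of the fixed locus $C^\zeta$, and it depends only on the order of $\zeta$.

By Kodaira vanishing, $\dim\mathcal R_j=\chi(\mathcal O(j))$ for all $j>-r$. By Kawasaki's Riemann--Roch theorem \cite{Kaw}, $\chi(\mathcal O(j))$ is a quasi-polynomial in $j$. It follows that $P$ is a rational function of degree at most $-r$. The same theorem shows that the poles of $P$ are the roots of unity with $m(\zeta)>0$, and that
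\begin{equation}\label{eq:pole}
P(q)\sim\frac{v_\zeta}{\det(1-\zeta|_{N_\zeta})}\,(1-q/\zeta)^{-m(\zeta)}\qquad(q\to\zeta).
\end{equation}
Here $N_\zeta$ is the normal space to the connected manifold $C^\zeta\setminus0$, and $v_\zeta>0$ is the degree of $\mathcal O(1)$ on $[(C^\zeta\setminus0)/\C^*]$. The number $v_\zeta$ depends only on the order of $\zeta$.

Since $\sum_\zeta m(\zeta)=\nu(1)=r$, the polynomial $P(q)\prod_\zeta(1-q/\zeta)^{m(\zeta)}$ has degree at most zero. So it equals $1$. By M\"obius inversion, there are integers $n_1,\dots,n_w$ with $m(\zeta)=\sum_{\zeta^b=1}n_b$ for all $\zeta$. Thus
\begin{equation}\label{eq:product}
P(q)=\prod_{b=1}^w(1-q^b)^{-n_b},\qquad\nu(T)=\sum_bn_b\lfloor bT\rfloor,\qquad r=\sum_bn_bb.
\end{equation}
Put $e_b=n_b-\#\{j:b_j=b\}$ and $e(q)=\sum_{b=1}^we_bq^b$. We must show that $e=0$.

\medskip\noindent\textbf{Step 2: comparison with the weights at $p$.}
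Let $\zeta=e^{2\pi iT}\in\mu_w$. Compute $m(\zeta)$ and $\age_T$ at $p$, and compare with Proposition \ref{prop:numerics} and \eqref{eq:product}. Writing $\{\cdot\}$ for the fractional part, we obtain
\begin{equation}\label{eq:relations}
\sum_{\zeta^b=1}e_b=0,\qquad\sum_be_b\{bT\}=0.
\end{equation}
Using the principal branch of the logarithm and the first relation, set
\[
\Lambda(\zeta)=-\sum_{\zeta^b\ne1}e_b\log(1-\zeta^b)=\sum_{k\ge1}\frac{e(\zeta^k)}k.
\]
We have $\arg(1-\zeta^b)=\pi(\{bT\}-\frac12)$. So \eqref{eq:relations}, applied to $\zeta$ and to $1$, shows that $\Lambda(\zeta)$ is real. Comparing \eqref{eq:pole} with \eqref{eq:product} gives
\[
\exp\Lambda(\zeta)=v_\zeta\prod_{\zeta^b=1}b^{n_b}.
\]
Hence $\Lambda(\zeta)$ depends only on the order of $\zeta$.

\medskip\noindent\textbf{Step 3: independence.}
We use the argument behind Franz's independence lemma. We prove that $e(\zeta)=0$ for $\zeta\in\mu_w$, by induction on the order $d$ of $\zeta$. The case $d=1$ is contained in \eqref{eq:relations}.

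For $d>1$, the function $k\mapsto e(\zeta^k)$ is supported on the units modulo $d$, by the inductive hypothesis. It has mean zero by \eqref{eq:relations}. So it is a combination $\sum c_\chi\chi$ of non-principal Dirichlet characters modulo $d$. For a unit $l$ we then have
\[
\Lambda(\zeta^l)=\sum_\chi c_\chi\,\chi(l)\,L(1,\chi).
\]
The left-hand side is independent of $l$, and $L(1,\chi)\ne0$ by Dirichlet's theorem. So every $c_\chi$ vanishes.

The polynomial $e(q)/q$ thus has $w$ roots and degree less than $w$. Hence $e=0$.
\end{proof}

\subsection{A covering family of rational curves}
We use the following orbifold version of Mori's theorem, due to Li and Zhou \cite[\S2]{LZ2}. A Fano orbifold $\mathcal D$ admits a non-constant representable map $\varphi:\mathbb P(1,l)\to\mathcal D$, for some $l$, such that
\begin{equation}\label{eq:mori}
-K_{\mathcal D}\cdot\varphi+\age(g^{-1})\le\dim\mathcal D+1,
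\end{equation}
where $g$ is the twisted sector of $\varphi$ at the orbifold point.

Let $\C^*$ act on $\C^2$ by $\sigma\cdot(z,v)=(\sigma^wz,\sigma v)$. For $p$ with stabiliser $\mu_w$, let $\mathcal M_p$ be the affine scheme of equivariant morphisms $u:\C^2\to C$ with $u(1,0)=p$.

\begin{prop}\label{prop:cover}
For some such $p$, the map $\mathrm{ev}:\mathcal M_p\to C$, $u\mapsto u(0,1)$, is surjective.
\end{prop}

\begin{proof}
Let $\varphi$ be as in \eqref{eq:mori}, and put $T=\deg\varphi^*\mathcal O(1)>0$. Its twisted sector is that of $e^{2\pi iT}$, and $\age(g^{-1})=n-m_T-\age_T$. By Proposition \ref{prop:numerics}, the inequality \eqref{eq:mori} reads $\nu(T)\le m_T$. So $T$ is the smallest period $1/w$, and $l=w$ by representability. Thus $\varphi$ is given by some $u\in\mathcal M_p$ with $u^{-1}(0)=\{0\}$.

Deformation theory and Riemann--Roch on $\mathbb P(1,w)$, as in \cite[\S2]{LZ2}, give
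\[
\dim_u\mathcal M_p\ge\chi(u^*TC)-\dim(T_pC)^{\mu_w}=(rT+n-\age_T)-m_T=n.
\]
It therefore suffices to show that $\mathrm{ev}$ is finite.

Rescaling $v$ defines a $\C^*$-action on $\mathcal M_p$, for which $\mathrm{ev}$ is equivariant. This action contracts $\mathcal M_p$ to the point $u_0(z,v)=z^{1/w}\cdot p$. By the graded Nakayama lemma, we only need to check that $\mathrm{ev}^{-1}(0)=\{u_0\}$ as a set.

Suppose that $u(0,1)=0$. Let $T'>0$ be the minimum of $\operatorname{ord}_{z=0}h(u(z,1))/\deg h$ over a set of homogeneous generators $h$ of $\mathcal R$. As $z\to0$, the point $z^{-T'}\cdot u(z,1)$ tends to a point of $C\setminus0$ fixed by $e^{2\pi iT'}$. So $T'\ge1/w$. But the polynomial $h(u(z,1))$ has degree at most $\deg h/w$. Hence every $h\circ u$ is independent of $v$, and $u=u_0$.
\end{proof}

\subsection{Constructing coordinates}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
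Take $p$ as in Proposition \ref{prop:cover}. Choose a $\mu_w$-invariant analytic slice $V$ to the orbit at $p$, with coordinates $y_2,\dots,y_n$ of weights $b_2,\dots,b_n$. Give the monomial $\prod y_j^{a_j}$ the weight $\sum a_jb_j\in\Z$.

For $h\in\mathcal R_d$, every monomial in the expansion of $h|_V$ has weight congruent to $d$ modulo $w$. Let $\mathcal P_d$ be the span of the monomials whose weight is at most $d$ and congruent to $d$. Truncating the expansion defines a linear map $\mathcal R_d\to\mathcal P_d$.

We claim that this map is injective. For $u\in\mathcal M_p$ and small $v$, write $u(1,v)=\sigma(v)\cdot y(v)$, with $\sigma(0)=1$ and $y(v)\in V$. Equivariance under $\mu_w$ and the condition $y(0)=p$ give $y_j(v)=O(v^{b_j})$. If $h$ is in the kernel, then $h(u(1,v))=O(v^{d+1})$. This is a polynomial of degree at most $d$ in $v$, so $h\circ u=0$. Since $u$ was arbitrary, Proposition \ref{prop:cover} gives $h=0$.

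Since $b_1=w$, the dimension of $\mathcal P_d$ is the coefficient of $q^d$ in $\prod_{j=1}^n(1-q^{b_j})^{-1}$. By Proposition \ref{prop:hilbert}, truncation is therefore bijective. Let $x_1\in\mathcal R_w$ have truncation $1$, and for $j\ge2$ let $x_j\in\mathcal R_{b_j}$ have truncation $y_j$.

The monomials of degree $d$ in $x_1,\dots,x_n$ have distinct terms of lowest weight on $V$, so they are linearly independent. There are $\dim\mathcal P_d=\dim\mathcal R_d$ of them. Thus $\mathcal R=\C[x_1,\dots,x_n]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wps}]
The case $n=1$ is clear, so let $n\ge2$. By \cite[Proposition 2.10]{LZ1}, $\mathcal X$ is Fano and $\mathcal O(\mathcal D)$ is ample. The isotropy groups act faithfully on the normal line to $\mathcal D$, since an element acting trivially on it would fix points outside $\mathcal D$. So $\mathcal R=\bigoplus_jH^0(\mathcal D,\mathcal O(j\mathcal D))$ defines a cone.

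Let $x_0$ be the section defining $\mathcal D$. The link of the cone is the contact boundary of a large sublevel set $W$ of the strictly plurisubharmonic function $-\log\|x_0\|^2$; see \cite[\S2]{LZ1}. This function is exhausting on $\C^n$ and has compact critical set. Hence $\widehat W$ is Liouville isomorphic to the standard $\C^n$ \cite{EG}. In particular, $W$ is contractible and $\SH(W;\mathbb F_2)=0$. By Theorem \ref{thm:cone}, $\mathcal R$ is a polynomial ring, with generators of some degrees $w_1,\dots,w_n$.

Let $\mathcal R'=\bigoplus_jH^0(\mathcal X,\mathcal O(j\mathcal D))$. Kodaira vanishing gives $\mathcal R'/x_0\mathcal R'=\mathcal R$. So $x_0$, together with lifts of the generators of $\mathcal R$, generates $\mathcal R'$. These $n+1$ elements are algebraically independent because $\dim\mathcal R'=n+1$. Finally, $\mathcal O(\mathcal D)$ is ample and the isotropy groups act faithfully on it. Therefore
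\[
\mathcal X=[(\operatorname{Spec}\mathcal R'\setminus0)/\C^*]=\mathbb P(1,w_1,\dots,w_n),\qquad\mathcal D=\{x_0=0\}.\qedhere
\]
\end{proof}

\end{document}
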